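# The Weyl constant of the volume spectrum grows like the square root of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the universal constant in the Weyl law for the volume spectrum of a $d$-manifold lies between $(1-o(1))\sqrt{2d/(\pi e)}$ and $(1+o(1))\sqrt{d/e}$. The lower bound comes from a sharp inequality between widths and Laplace eigenvalues, valid for every index under nonnegative Ricci curvature. We also prove that the asymptotic optimality conjecture of Marques and Neves fails on every closed manifold of dimension at least three, including round spheres and flat tori.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d$ and volume $|M|$. Write
$$-\Delta\varphi_j=\lambda_j^2\varphi_j,\qquad 0=\lambda_0<\lambda_1\le\lambda_2\le\cdots .$$
Let $\omega_p(M)$ be the $p$-width of Gromov and Guth [Gr, Gu, MN]. Let $v_d$ be the volume of the unit ball in $\mathbb R^d$, and let $s_d$ be the volume of the unit sphere $S^d$.

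Liokumovich, Marques and Neves [LMN] proved that there is a constant $a_d$, which they denote by $a(d-1)$, such that
$$\omega_p(M)\sim a_d\,|M|^{1-1/d}p^{1/d}\qquad(p\to\infty).\tag{1.1}$$
By the classical Weyl law, this is equivalent to
$$\frac{\omega_p(M)}{\lambda_p|M|}\longrightarrow\alpha_d:=\frac{a_d\,v_d^{1/d}}{2\pi}.\tag{1.2}$$
The first open question in [LMN] is to compute this constant. Nodal sets of eigenfunctions on the round sphere are proposed there as candidates for asymptotically optimal sweepouts.

More generally, set
$$\Phi_p(M)=\sup\big\{\mathbf M(\partial\{f<0\}):\ 0\ne f\in\operatorname{span}(\varphi_0,\dots,\varphi_p)\big\}.$$
Beck, Becker-Kahn and Hanin [BBH] proved that these nodal sets form an admissible $p$-sweepout, so that $\omega_p\le\Phi_p$. The *asymptotic optimality conjecture* of Marques and Neves [MN, §9] asserts that $\Phi_p/\omega_p\to1$.

### Previous results

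Polynomial sweepouts of $S^d$ and Crofton's formula give
$$\alpha_d\le\beta_d:=\frac{s_{d-1}}{s_d}=\frac{d\,v_d}{2\pi v_{d-1}}=\frac{\Gamma(\frac{d+1}2)}{\sqrt\pi\,\Gamma(\frac d2)}\sim\sqrt{\frac d{2\pi}};$$
see [Gu, Ta]. Equivalently, $a_d\le b_d:=2\pi\beta_dv_d^{-1/d}$.

Chodosh and Mantoulidis [CM] proved that equality holds for surfaces, where $a_2=\sqrt\pi$. Sun [Su] recently showed that trigonometric polynomials give every width of every flat two-torus.

For $d\ge3$ the constant is unknown. The best explicit bounds we know of are
$$1\le a_d\le b_d\sim d/\sqrt e.$$
The lower one comes from applying the Lusternik–Schnirelmann inequality of [Gu, LMN] to a subdivided cube.

Talipov [Ta] recently found counterexamples to the conjecture in each dimension. He showed that $\limsup\Phi_p/\omega_p>1$ on sufficiently flattened ellipsoids. The announced counterexamples to Yau's nodal upper bound [O] would give further special metrics. Both constructions use eigenfunctions with unusually large nodal sets. They do not address round spheres, flat tori, or the question whether $\alpha_d=\beta_d$.

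### New results

**Theorem 1.** *We have $\alpha_d\ge1/\pi$ for all $d\ge3$, and $\limsup_{d\to\infty}\alpha_d\le1/\sqrt{2\pi}$. Consequently*
$$0.483\ldots=\sqrt{\frac2{\pi e}}\ \le\ \liminf_{d\to\infty}\frac{a_d}{\sqrt d}\ \le\ \limsup_{d\to\infty}\frac{a_d}{\sqrt d}\ \le\ \frac1{\sqrt e}=0.606\ldots$$

The second assertion follows from the first because $v_d^{1/d}\sim\sqrt{2\pi e/d}$. Thus $\omega_p/|M|$ and $\lambda_p$ agree asymptotically up to a factor that is bounded above and below independently of the dimension.

The lower bound is a consequence of the following inequality.

**Theorem 2.** *If $d\ge3$ and $\operatorname{Ric}_M\ge0$, then for every $p\ge1$,*
$$\omega_p(M)\ \ge\ \frac1\pi\,\lambda_p\,|M|.$$
*For every $d\ge3$ and every $p$, equality holds on some flat torus. On every flat torus $T$ of dimension at least three, $\omega_1(T)=\omega_2(T)=\lambda_1|T|/\pi$.*

The third theorem decides the Marques–Neves conjecture for each manifold of dimension at least three.

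**Theorem 3.** *Let $d\ge3$. Then $\alpha_d<\beta_d$, and every closed $d$-dimensional Riemannian manifold satisfies*
$$\liminf_{p\to\infty}\frac{\Phi_p(M)}{\omega_p(M)}\ \ge\ \frac{\beta_d}{\alpha_d}\ >\ 1.$$
*On round spheres and flat tori the ratio converges to $\beta_d/\alpha_d$.*

By Theorem 1, the factor $\beta_d/\alpha_d$ lies between $(1-o(1))\sqrt d$ and $(1+o(1))\sqrt{\pi d/2}$. The hypothesis $d\ge3$ is necessary, by [CM]. In dimension three our proofs give $1.24<a_3<2.456$, whereas $b_3=2.481\ldots$

We do not determine the exact value of $a_d$, and we do not prove that $a_d/\sqrt d$ converges.

### Methods and credit

Theorem 2 is a sharp analogue, for all widths, of Buser's inequality [Bu]. Ledoux's heat-flow argument [Le], combined with the Borsuk–Ulam theorem, would give a smaller constant. We instead use Modica's gradient bound [Mo] to show that Allen–Cahn min-max values [GG] are monotone in the scale parameter. Dey's theorem [De] relates them to $\omega_p$ at small scales, and we estimate them at the scale $1/\lambda_p$.

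For the upper bound in Theorem 1 we use a random subspace of the span of the first eigenfunctions, as in Milman's proof of Dvoretzky's theorem [MS]. In this subspace, every function has nodal volume at most roughly that of a Gaussian random wave. The dimension drops by a factor polynomial in $d$, which is harmless because only $p^{1/d}$ enters (1.1). We use the integration by parts of Dong and Sogge–Zelditch [Do, SZ]. Our separate treatment of degenerate zeros is in the spirit of [NS, NZ].

The inequality $\alpha_d<\beta_d$ comes from a link with Shephard's problem. In dimensions $d\ge3$, but not in dimension two, a symmetric convex body can have larger shadows than a ball in every direction and yet have smaller volume (Petty [Pe]; see also Schneider [Sc1]). We show that such bodies are better frequency regions than the ball.

## 2. Preliminaries

A *$p$-sweepout* is a flat-continuous map from a finite cubical complex $X$ to the space of mod 2 boundaries in $M$, with no concentration of mass, such that $w^p\ne0$. Here $w\in H^1(X;\mathbb Z_2)$ is the class of the double cover $\widetilde X\to X$ given by the two choices of filling. The width $\omega_p$ is the infimum over $p$-sweepouts of the supremum of the mass.

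Write $\mathcal A(f)=\mathbf M(\partial\{f<0\})$ for the perimeter of $\{f<0\}$. If $V$ is a $(p+1)$-dimensional space of finite linear combinations of eigenfunctions, then [BBH, Theorem 2] gives
$$\omega_p(M)\le\sup_{0\ne f\in V}\mathcal A(f).\tag{2.1}$$

A trigonometric polynomial on a flat torus $T$ will mean a real-valued finite sum $\sum c_\xi e^{i\xi\cdot x}$. The vectors $\xi$ are its *frequencies*. Put $T_R=\mathbb R^d/(R\mathbb Z)^d$.

**Lemma 2.1.** *Suppose that for all large $R$ there is a space of trigonometric polynomials on $T_R$ of dimension at least $(\rho-o(1))R^d$, all of whose nonzero elements satisfy $\mathcal A(f)\le A|T_R|$. Then $a_d\le A\rho^{-1/d}$.*

*Proof.* Rescaling and (2.1) give $\omega_p(T_1)\le AR$ for some $p\ge(\rho-o(1))R^d$. Now apply (1.1). ∎

Let $f\ne0$ be a trigonometric polynomial on $T$. The reduced boundary $\Sigma_f$ of $\{f<0\}$ is a rectifiable subset of $\{f=0\}$, and $\mathcal A(f)=\mathcal H^{d-1}(\Sigma_f)<\infty$. Let $\nu$ be its outer unit normal.

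Suppose that the lines in the unit direction $\theta$ are closed. The area formula gives, for every Borel set $B$,
$$\int_{\Sigma_f\cap B}|\nu\cdot\theta|\,d\mathcal H^{d-1}=\int\#(\Sigma_f\cap B\cap\ell)\,d\ell .\tag{2.2}$$
Here $\ell$ ranges over these closed lines, and $d\ell$ is normalized by $\int(\int_\ell g)\,d\ell=\int_Tg$. For almost every $\ell$ we have $f|_\ell\not\equiv0$.

## 3. Widths and eigenvalues: proof of Theorem 2

In this section $d\ge3$ and $\operatorname{Ric}_M\ge0$.

### 3.1. The energy

Fix $\delta>0$ and let
$$G(t)=\sqrt{1+\delta^2-t^2}-\delta .$$
This function is smooth near $[-1,1]$, positive on $(-1,1)$, and zero at $\pm1$. Also $G''<0$.

Choose a smooth even function $W$ on $\mathbb R$ that equals $G^2/2$ near $[-1,1]$, has $W'>0$ on $(1,\infty)$, and has $W''$ equal to a positive constant near infinity. Then $W$ is a double-well potential: its only critical points are a local maximum at $0$ and nondegenerate minima $W(\pm1)=0$. Moreover,
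$$2W(t)\ge G(0)^2-t^2\quad(t\in\mathbb R),\qquad \sigma:=\int_{-1}^1\sqrt{2W}\le\frac\pi2 .\tag{3.1}$$
Indeed, on $[-1,1]$ the function $G(t)^2+t^2=1+2\delta^2-2\delta\sqrt{1+\delta^2-t^2}$ is smallest at $0$. For $|t|\geq1$ we use $0<G(0)<1$. The bound on $\sigma$ follows from $G(t)\le\sqrt{1-t^2}$.

On $H^1(M)$ define
$$E_\varepsilon(u)=\int_M\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad D_\varepsilon(u)=\partial_\varepsilon E_\varepsilon(u)=\int_M\frac12|\nabla u|^2-\frac{W(u)}{\varepsilon^2}.$$

Call a compact set $\mathcal K=-\mathcal K\subset H^1(M)$ *$p$-essential* if every odd continuous map $\mathcal K\to\mathbb R^p$ has a zero. Odd continuous images of $p$-essential sets are $p$-essential. Put
$$c_\varepsilon=\inf_{\mathcal K\ p\text{-essential}}\ \max_{\mathcal K}E_\varepsilon .$$

We use Dey's comparison theorem [De, Theorem 1.2], which holds on every closed manifold of dimension at least three, in the following form. *Given a mass-continuous $p$-sweepout with maximal mass $L$, and $\eta>0$, for all sufficiently small $\varepsilon$ there is an equivariant continuous map $\widetilde X\to H^1(M)$ whose values satisfy $E_\varepsilon\le\sigma L+\eta$.*

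The image of this map is $p$-essential, because an equivariant map $\widetilde X\to S^{p-1}$ would force $w^p=0$. Mass-continuous sweepouts suffice to compute $\omega_p$ [LMN, §2]. Hence
$$\limsup_{\varepsilon\to0}c_\varepsilon\le\sigma\,\omega_p(M).\tag{3.2}$$

### 3.2. Monotonicity

The first lemma is Modica's inequality. We include the proof for our potential.

**Lemma 3.1.** *If $u$ is a critical point of $E_\varepsilon$, then $\varepsilon^2|\nabla u|^2\le2W(u)$. In particular $D_\varepsilon(u)\le0$.*

*Proof.* We have $\varepsilon^2\Delta u=W'(u)$. Since $W'$ is smooth and globally Lipschitz, $u$ is smooth. By the strong maximum principle, either $u\equiv\pm1$, in which case there is nothing to prove, or $|u|<1$.

In the second case put $h=\varepsilon\int_0^u dt/G(t)$ and $Q=|\nabla h|^2$. Then $\varepsilon\nabla u=G(u)\nabla h$, and the equation becomes
$$\varepsilon\Delta h=G'(u)(1-Q).$$
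At a maximum point of $Q$ we have $\nabla Q=0$, and Bochner's formula gives
$$0\ge\tfrac12\Delta Q\ge\langle\nabla h,\nabla\Delta h\rangle=\varepsilon^{-2}G''(u)G(u)\,Q(1-Q).$$
Since $G''G<0$ on $(-1,1)$, we conclude that $\max Q\le1$. This is the claim. ∎

**Lemma 3.2.** *The function $\varepsilon\mapsto c_\varepsilon$ is nonincreasing.*

*Proof.* Fix $0<\varepsilon_0<\varepsilon_1$, a $p$-essential set $\mathcal K$, and $\eta>0$. Put $L=\max_{\mathcal K}E_{\varepsilon_0}$ and $L'=L\varepsilon_1/\varepsilon_0$. The $H^1$-gradient
$$\operatorname{grad}E_\varepsilon(u)=(1-\Delta)^{-1}\big(-\varepsilon\Delta u+\varepsilon^{-1}W'(u)\big)$$
is odd in $u$ and jointly continuous. It is globally Lipschitz in $u$, uniformly for $\varepsilon\in[\varepsilon_0,\varepsilon_1]$.

We claim that there is $\kappa>0$ such that, for $\varepsilon\in[\varepsilon_0,\varepsilon_1]$,
$$E_\varepsilon(u)\le L'\ \text{ and }\ \|\operatorname{grad}E_\varepsilon(u)\|\le\kappa\quad\Longrightarrow\quad D_\varepsilon(u)\le\eta.\tag{3.3}$$
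Otherwise there is a sequence $(\varepsilon^{(j)},u_j)$ with energies at most $L'$, gradients tending to zero, and $D_{\varepsilon^{(j)}}(u_j)>\eta$. Since $W$ grows quadratically, $u_j$ is bounded in $H^1$. Pass to a subsequence along which $\varepsilon^{(j)}\to\varepsilon$ and $u_j\to u$ in $L^2$.

Then $W'(u_j)$ converges in $L^2$. Since the gradients tend to zero, $\Delta u_j$ converges in $H^{-1}$. Therefore $u_j\to u$ in $H^1$. The limit is a critical point of $E_\varepsilon$ with $D_\varepsilon(u)\ge\eta$, contrary to Lemma 3.1. This proves (3.3).

Choose $\Lambda$ with $\Lambda\kappa^2\ge L'/\varepsilon_0$, and solve the ordinary differential equation
$$\frac{du_\varepsilon}{d\varepsilon}=-\Lambda\operatorname{grad}E_\varepsilon(u_\varepsilon),\qquad u_{\varepsilon_0}\in\mathcal K,$$
on $[\varepsilon_0,\varepsilon_1]$. Along a solution,
$$\frac d{d\varepsilon}E_\varepsilon(u_\varepsilon)=D_\varepsilon(u_\varepsilon)-\Lambda\|\operatorname{grad}E_\varepsilon(u_\varepsilon)\|^2.\tag{3.4}$$
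Since $D_\varepsilon\le E_\varepsilon/\varepsilon$, the energy stays at most $L'$, and so $D_\varepsilon(u_\varepsilon)\le L'/\varepsilon_0$. When the gradient has norm greater than $\kappa$, the right side of (3.4) is therefore nonpositive. Otherwise it is at most $\eta$, by (3.3).

The map $u_{\varepsilon_0}\mapsto u_{\varepsilon_1}$ is odd and continuous. Hence $c_{\varepsilon_1}\le L+\eta(\varepsilon_1-\varepsilon_0)$. Let $\eta\to0$ and take the infimum over $\mathcal K$. ∎

### 3.3. Conclusion

Take $\varepsilon=1/\lambda_p$. Every $p$-essential set contains a function $u$ orthogonal to $\varphi_0,\dots,\varphi_{p-1}$. This function satisfies $\int|\nabla u|^2\ge\lambda_p^2\int u^2$, so by (3.1),
$$E_\varepsilon(u)\ge\frac{\lambda_p}2\int_M\big(u^2+2W(u)\big)\ge\frac{\lambda_p}2G(0)^2|M|.$$
Lemma 3.2, (3.2) and (3.1) now give
$$\frac{\lambda_p}2G(0)^2|M|\le c_{1/\lambda_p}\le\frac\pi2\,\omega_p(M).$$
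As $\delta\to0$ we have $G(0)\to1$. This proves the inequality in Theorem 2.

For equality, let $k=\lceil p/2\rceil$ and $M=(\mathbb R/2\pi\mathbb Z)\times T'$, where $T'$ is a flat torus with $\lambda_1(T')>k$. Then $\lambda_p(M)=k$. Trigonometric polynomials of degree at most $k$ in the first variable form a space of dimension $2k+1\ge p+1$. By (2.1),
$$\omega_p(M)\le2k|T'|=\lambda_p|M|/\pi .$$

Finally, let $T$ be any flat torus and let $\xi$ be a frequency with $|\xi|=\lambda_1$. A nonzero combination of $1$, $\cos(\xi\cdot x)$ and $\sin(\xi\cdot x)$ vanishes on at most two level sets of $e^{i\xi\cdot x}$. Each has area $\lambda_1|T|/2\pi$. Hence $\omega_2\le\lambda_1|T|/\pi\le\omega_1\le\omega_2$. ∎

Applying Theorem 2 to a flat torus and using (1.2) gives $\alpha_d\ge1/\pi$. This is the lower bound in Theorem 1.

## 4. Random subspaces: the upper bound in Theorem 1

Fix $\varepsilon\in(0,1/4)$. We take $d$ large in terms of $\varepsilon$, and then let $R\to\infty$.

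Let $T=T_R$. Write $\mu$ for normalized volume on $T$ and $\langle g\rangle=\int g\,d\mu$. Let $V$ be the space of trigonometric polynomials with frequencies in the closed unit ball, with norm $\|f\|^2=\langle f^2\rangle$. Its dimension is
$$N\sim v_d\,(R/2\pi)^d .$$
By Parseval's identity, each of $\|\nabla f\|$, $\|\Delta f\|$, $\|\partial_i\nabla f\|$ and $\|\partial_i^kf\|$ is at most $\|f\|$.

### 4.1. A deterministic estimate

**Lemma 4.1.** *If $d\ge4$, $f\in V$ and $\|f\|=1$, then*
$$\frac{\mathcal A(f)}{|T|}\le\frac{\langle|\Delta f|\rangle}{2(1-3\varepsilon)}+200\,d\,\mu\{|f|<d^{-2}\}+d^5\mu\{|\nabla f|<1-2\varepsilon\}+\frac{400\,d^5}{16^{d}}+\frac1{\varepsilon^2d}.$$

*Proof.* Let $B=\{|\nabla f|<1-3\varepsilon\}$. On $\Sigma_f$ we have $\nabla f\cdot\nu=|\nabla f|$. The divergence theorem and $\int_T\Delta f=0$ give
$$(1-3\varepsilon)\,\mathcal H^{d-1}(\Sigma_f\setminus B)\le\int_{\Sigma_f}|\nabla f|=\int_{\{f<0\}}\Delta f\le\frac12\int_T|\Delta f|.\tag{4.1}$$
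It remains to estimate $\Sigma_f\cap B$.

Fix $i$ and a closed line $\ell$ parallel to $e_i$ on which $g=f|_\ell$ is not identically zero. The line has length $R$, and $g$ has at most $R/\pi$ zeros.

Call a closed arc $I\subset\ell$ *crowded* if, for some integer $k\ge d$, it has length $k/100$ and contains at least $k$ zeros of $g$. Such an arc has length less than $R/300$. Call a zero *crowded* if it lies in a crowded arc.

*Step 1: crowded zeros.* Let $I$ be a crowded arc of length $k/100$. By Rolle's theorem, $g^{(k-1)}$ vanishes somewhere in $I$. The interpolation remainder formula at $k-1$ of the zeros then gives
$$\sup_I|g|\le\frac{|I|^{k-1}}{(k-1)!}\sup_I|g^{(k-1)}|\le\frac{|I|^{k-1}}{(k-1)!}\int_I|g^{(k)}|.$$
We have $|I|^k/(k-1)!\le k(e/100)^k\le4^{-k}$. By Cauchy–Schwarz,
$$\int_Ig^2\le16^{-k}\int_I|g^{(k)}|^2\le\int_IH_i,\qquad\text{where } H_i:=\sum_{j\ge d}16^{-j}|\partial_i^jf|^2 .$$
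Note that $\langle H_i\rangle\le2\cdot16^{-d}$. Since $1\le\mathbf 1_{\{|f|<d^{-2}\}}+d^4f^2$, we obtain
$$|I|\le\int_IY_i,\qquad\text{where } Y_i:=\mathbf 1_{\{|f|<d^{-2}\}}+d^4H_i .$$

If a crowded arc $I$ contains more than $100|I|$ zeros, lengthening it by $1/100$ gives another crowded arc. This process terminates. Thus the crowded zeros are covered by finitely many crowded arcs $I$, each containing exactly $100|I|$ zeros.

If three of these arcs share a point, one of them lies in the union of the other two. After discarding redundant arcs, every point therefore lies in at most two. Hence
$$\#\{\text{crowded zeros}\}\le200\int_\ell Y_i.\tag{4.2}$$

*Step 2: the other zeros in $B$.* Put $r=d^{-3}$, so that $r\le d/100$. Every closed arc of length $r$ contains fewer than $d$ uncrowded zeros.

Let $x\in B$ be an uncrowded zero, and let $J_x=[x,x+r]\subset\ell$. Either $|\nabla f|<1-2\varepsilon$ throughout $J_x$, or $\int_{J_x}|\partial_i\nabla f|\ge\varepsilon$. In the second case $\int_{J_x}|\partial_i\nabla f|^2\ge\varepsilon^2/r$. In both cases,
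$$1\le\int_{J_x}Y_i',\qquad\text{where } Y_i':=r^{-1}\mathbf 1_{\{|\nabla f|<1-2\varepsilon\}}+r\varepsilon^{-2}|\partial_i\nabla f|^2 .$$
Every point belongs to fewer than $d$ of the arcs $J_x$. Hence
$$\#\{\text{uncrowded zeros in }B\}\le d\int_\ell Y_i'.\tag{4.3}$$

*Step 3: summation.* Since $\sum_i|\nu_i|\ge1$, formulas (2.2), (4.2) and (4.3) give
$$\frac{\mathcal H^{d-1}(\Sigma_f\cap B)}{|T|}\le\sum_{i=1}^d\big(200\langle Y_i\rangle+d\langle Y_i'\rangle\big).$$
The right side is at most the sum of the last four terms in the statement. Adding (4.1) completes the proof. ∎

### 4.2. Choosing the subspace

The following three functions are $1$-Lipschitz on the unit sphere of $V$:
$$F_1(f)=\langle|\Delta f|\rangle,\qquad F_2(f)=\langle(2d^{-2}-|f|)_+\rangle,\qquad F_3(f)=\langle(1-\varepsilon-|\nabla f|)_+\rangle .$$

We first estimate their means. A uniformly distributed unit vector is $f=\gamma/\|\gamma\|$, where $\gamma$ is a standard Gaussian vector in $V$. Its law is translation invariant. As $R\to\infty$, we have $\|\gamma\|/\sqrt N\to1$ in probability, and the frequencies equidistribute in the unit ball.

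It follows that $f(x)$, $\nabla f(x)$ and $\Delta f(x)$ converge in law to centered Gaussians with covariances
$$1,\qquad \frac1{d+2}\,\mathrm{Id},\qquad \frac d{d+4},$$
respectively. These are the averages of $1$, $\xi\otimes\xi$ and $|\xi|^4$ over the ball. The second moments are uniformly bounded, so
$$\lim_{R\to\infty}\mathbb EF_1\le\sqrt{2/\pi},\qquad \lim_{R\to\infty}\mathbb EF_2\le\frac{4d^{-4}}{\sqrt{2\pi}},\qquad \lim_{R\to\infty}\mathbb EF_3\le\mathbb P\big(\chi_d^2<(1-\varepsilon)^2(d+2)\big).$$
The last probability is exponentially small in $d$. In particular it is at most $\tau:=d^{-7}$ for large $d$.

Lévy's concentration inequality [MS] states that, for an absolute constant $c>0$, every $1$-Lipschitz function on $S^{N-1}$ satisfies
$$\mathbb P(|F-\mathbb EF|>t)\le2e^{-ct^2N}.$$
Let $n=\lceil d^{-15}N\rceil$. Take a $\tau/2$-net with at most $(5/\tau)^n$ points in the unit sphere of an $n$-dimensional subspace of $V$, and rotate it at random. The probability that some $F_j$ differs from its mean by more than $\tau/2$ at some point of the net is at most
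$$6\,(5d^7)^n\exp(-c\,d^{-14}N/4).$$
This is less than $1$ for large $d$ and then large $R$.

We therefore obtain an $n$-dimensional subspace $V'\subset V$ on whose unit sphere
$$F_1\le\sqrt{2/\pi}+2d^{-7},\qquad F_2\le3d^{-4},\qquad F_3\le3d^{-7}.$$
By Markov's inequality, every unit vector $f\in V'$ satisfies
$$\mu\{|f|<d^{-2}\}\le3d^{-2},\qquad \mu\{|\nabla f|<1-2\varepsilon\}\le3\varepsilon^{-1}d^{-7}.$$
Lemma 4.1 now gives, for every nonzero $f\in V'$,
$$\frac{\mathcal A(f)}{|T|}\le\frac1{(1-3\varepsilon)\sqrt{2\pi}}+\frac{C_\varepsilon}d ,$$
where $C_\varepsilon$ depends only on $\varepsilon$.

Apply Lemma 2.1 with $\rho=d^{-15}v_d/(2\pi)^d$. By (1.2),
$$\alpha_d\le d^{15/d}\left(\frac1{(1-3\varepsilon)\sqrt{2\pi}}+\frac{C_\varepsilon}d\right).$$
Let $d\to\infty$ and then $\varepsilon\to0$. This completes the proof of Theorem 1. ∎

## 5. Shadows of convex bodies: $\alpha_d<\beta_d$ for every $d\ge3$

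Let $K=-K\subset\mathbb R^d$ be a convex body with support function $h_K$ and surface area measure $S_K$. For a unit vector $\nu$, let $P_K(\nu)$ be the $(d-1)$-volume of the orthogonal projection of $K$ onto $\nu^\perp$. Put $m(K)=\min_\nu P_K(\nu)$. We use the standard formulas [Sc2, Chapter 5]
$$P_K(\nu)=\frac12\int|\nu\cdot\theta|\,dS_K(\theta),\qquad d\,|K|=\int h_K\,dS_K.\tag{5.1}$$

**Proposition 5.1.** *If $f\ne0$ is a trigonometric polynomial on a flat torus $T$ with frequencies in $K$, then*
$$\mathcal A(f)\le\frac{d\,|K|}{2\pi\,m(K)}\,|T|.$$
*Consequently $a_d\le d\,|K|^{1-1/d}/m(K)$.*

*Proof.* On a closed line $\ell$ with unit direction $\theta$, the frequencies of $f|_\ell$ have absolute value at most $h_K(\theta)$. So $f|_\ell$ has at most $h_K(\theta)|\ell|/\pi$ zeros unless it vanishes identically. By (2.2),
$$\int_{\Sigma_f}|\nu\cdot\theta|\,d\mathcal H^{d-1}\le\frac{h_K(\theta)}\pi|T|.$$
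(In the plane, this slicing step also appears in [Su, §2].) Closed directions are dense, so the inequality holds for every unit vector $\theta$.

Integrate it against $dS_K(\theta)$. By (5.1), we get $2m(K)\mathcal A(f)\le d|K||T|/\pi$.

The second assertion follows from Lemma 2.1 with $\rho=|K|/(2\pi)^d$. ∎

For the ball, the proposition gives exactly $a_d\le b_d$. The bodies with large shadows constructed by Ball [Ba] give a second proof that $a_d=O(\sqrt d)$, without the constant of Theorem 1. We now give explicit bodies that do better than the Euclidean ball in every dimension $d\ge3$.

**Dimension three.** Following Petty [Pe], we use a double cone:
$$K=\Big\{\xi:\sqrt{\xi_1^2+\xi_2^2}+|\xi_3|\le1\Big\},\qquad |K|=\frac{2\pi}3 .$$
The measure $S_K$ has mass $2\sqrt2\,\pi$ and is uniformly distributed over the vectors $(\cos\psi,\sin\psi,\pm1)/\sqrt2$.

By symmetry it suffices to consider $\nu=(b,0,a)$ with $a^2+b^2=1$. Let $\mathbb E$ denote the average over $\psi$ and the sign. The average of $|x\pm y|$ over the sign is $\max(|x|,|y|)$. Hence
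$$P_K(\nu)=\pi\,\mathbb E|b\cos\psi\pm a|\ \ge\ \pi\,\mathbb E|b\cos\psi\pm a\sin\psi|=2 .$$
Proposition 5.1 gives
$$a_3\le\frac32\Big(\frac{2\pi}3\Big)^{2/3}=\frac{\pi}{2^{5/3}}\,b_3<b_3,$$
because $\pi^3<32$.

**Dimensions $d\ge4$.** Take $K=\{\sum|\xi_i|\le1\}$, so that $|K|=2^d/d!$. Its $2^d$ facets have area $\sqrt d/(d-1)!$ and unit normals $\epsilon/\sqrt d$, where $\epsilon\in\{\pm1\}^d$.

Szarek's sharp Khintchine inequality [Sz] states that $\mathbb E_\epsilon|\epsilon\cdot\nu|\ge|\nu|/\sqrt2$. Hence
$$P_K(\nu)=\frac{2^{d-1}}{(d-1)!}\,\mathbb E_\epsilon|\epsilon\cdot\nu|\ge\frac{2^{d-1}}{\sqrt2\,(d-1)!},$$
and Proposition 5.1 gives $a_d\le\sqrt2\,(d!)^{1/d}$.

It remains to prove that $q_d:=b_d^d/(2^{d/2}d!)$ exceeds $1$. The identity $v_ds_d=2(2\pi)^d/d!$ gives
$$q_d=\frac{\beta_d^d\,s_d}{2^{1+d/2}},\qquad q_4=\frac{27\pi^2}{256}>1,\qquad \frac{q_{d+1}}{q_d}=\frac1{\sqrt2}\Big(\frac{\beta_{d+1}}{\beta_d}\Big)^d .$$
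The number $\log(\beta_{d+1}/\beta_d)$ is the centered second difference of $\log\Gamma$ at $(d+1)/2$ with step $1/2$. We have $(\log\Gamma)''(x)=\sum_{j\ge0}(x+j)^{-2}\ge1/x$, and $1/x$ is convex. This second difference is therefore at least $1/(2(d+1))$. For $d\ge4$ it follows that
$$d\log\frac{\beta_{d+1}}{\beta_d}\ge\frac25>\frac12\log2 .$$
Thus $q_d$ is increasing for $d\ge4$.

We have proved that $a_d<b_d$, or equivalently $\alpha_d<\beta_d$, for every $d\ge3$.

## 6. Nodal sweepouts of an arbitrary manifold

**Proposition 6.1.** *On every closed smooth Riemannian manifold of dimension $d\ge2$,*
$$\liminf_{p\to\infty}\frac{\Phi_p(M)}{\lambda_p|M|}\ge\beta_d .$$

*Proof.* Fix a small $\delta>0$. We transplant to $M$ a Euclidean function whose zero set is a nearly isotropic union of hyperplanes.

*Step 1: the model.* For a unit vector $\theta$, the average of $|\theta\cdot\theta'|$ over $\theta'\in S^{d-1}$ is $2v_{d-1}/(dv_d)=1/(\pi\beta_d)$. Take $n$ well-distributed unit vectors, with $n$ large, multiply them by $(1-2\delta)\pi\beta_d/n$, and perturb them slightly. This gives pairwise nonparallel vectors $\xi_1,\dots,\xi_n\in\mathbb Q^d$ such that
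$$\max_{|\theta|=1}\sum_j|\xi_j\cdot\theta|<1-\delta,\qquad \frac1\pi\sum_j|\xi_j|>(1-3\delta)\beta_d .$$

Let $P(y)=\prod_j\sin(\xi_j\cdot y)$. Its frequencies $\sum_j\pm\xi_j$ have length less than $1-\delta$. It changes sign across $n$ families of parallel hyperplanes with spacings $\pi/|\xi_j|$.

Since the $\xi_j$ are rational, $P$ has a cubical period cell. Choose such an open cell $Q$ with no face contained in a zero hyperplane. The perimeter of $\{P<0\}$ in $Q$ is $|Q|\sum_j|\xi_j|/\pi$.

The set $\{P=0\}$ has measure zero, and perimeter is lower semicontinuous. Hence there is $\tau>0$ such that
$$\|g-P\|_{L^2(Q)}\le\tau\quad\Longrightarrow\quad\operatorname{Per}(\{g<0\};Q)\ge(1-3\delta)\beta_d|Q|.\tag{6.1}$$
The same holds on every translate of $Q$ by a period.

*Step 2: transplantation.* By Vitali's covering theorem and rescaled normal coordinates, there are finitely many disjoint open sets $U_i\subset M$ with $\sum|U_i|>(1-\delta)|M|$, and charts $\kappa_i$ from $U_i$ onto Euclidean balls, such that
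$$(1-\delta)|v|\le|d\kappa_i(v)|\le|v|$$
for all tangent vectors $v$.

Choose slightly smaller balls $\Omega_i\Subset\kappa_i(U_i)$ with $\sum|\Omega_i|\ge(1-\delta)^{d+1}|M|$. Choose $\chi_i\in C_c^\infty(U_i)$ equal to $1$ on $\kappa_i^{-1}(\Omega_i)$. Set
$$F_\lambda=\sum_i\chi_i\cdot P(\lambda\kappa_i),\qquad f_\lambda=\Pi_\lambda F_\lambda,$$
where $\Pi_\lambda$ is the orthogonal projection onto the span of the $\varphi_j$ with $\lambda_j<\lambda$.

The function $F_\lambda$ is a fixed finite linear combination of terms $\chi e^{i\lambda\psi}$, with $\psi$ real and $|\nabla\psi|\le1-\delta$ on the support of $\chi$. For each fixed integer $k$,
$$\|(1-\Pi_\lambda)(\chi e^{i\lambda\psi})\|_{L^2}\le\lambda^{-2k}\|\Delta^k(\chi e^{i\lambda\psi})\|_{L^2}\le(1-\delta)^{2k}\|\chi\|_{L^2}+O_k(\lambda^{-1}).$$
Letting $\lambda\to\infty$ and then $k\to\infty$ shows that $\|f_\lambda-F_\lambda\|_{L^2}\to0$.

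*Step 3: counting cells.* On the ball $\lambda\Omega_i$ put $g(y)=f_\lambda(\kappa_i^{-1}(y/\lambda))$. By Step 2,
$$\int_{\lambda\Omega_i}|g-P|^2=o(\lambda^d).$$
This ball contains $(1+o(1))\lambda^d|\Omega_i|/|Q|$ disjoint period cells. By Chebyshev's inequality, all but $o(\lambda^d)$ of them satisfy the hypothesis of (6.1).

Scale back, and use that $\kappa_i$ does not increase areas. This gives
$$\mathcal A(f_\lambda)\ge(1-o(1))(1-3\delta)(1-\delta)^{d+1}\beta_d\,\lambda|M|.$$
For $\lambda=\lambda_p$ with $p$ large, $f_\lambda$ is a nonzero element of $\operatorname{span}(\varphi_0,\dots,\varphi_p)$. Let $p\to\infty$ and then $\delta\to0$. ∎

**Proof of Theorem 3.** Section 5 gives $\alpha_d<\beta_d$. Proposition 6.1 and (1.2) give $\liminf\Phi_p/\omega_p\ge\beta_d/\alpha_d$.

It remains to check that $\Phi_p\le\beta_d\lambda_p|M|$ on flat tori and round spheres. On a flat torus this is Proposition 5.1, applied to the ball of radius $\lambda_p$.

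On the unit sphere $S^d$, write $\lambda_p^2=k(k+d-1)$, so that $k\le\lambda_p$. A nonzero function $f$ in the span of $\varphi_0,\dots,\varphi_p$ is a polynomial of degree at most $k$. It has at most $2k$ zeros on almost every great circle. Crofton's formula gives $\mathcal A(f)\le k\,s_{d-1}\le\beta_d\lambda_ps_d$. ∎
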